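\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{eg}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The threshold for absolute continuity]{The entropy threshold for absolute continuity of stationary measures}
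\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a random composition of finitely many real-analytic Anosov diffeomorphisms of $\TT^2$ with common cones, whose stable and unstable directions are random at every point. We prove that the stationary SRB measure is absolutely continuous if and only if $h+\lambda^u+\lambda^s>0$, where $h$ is the entropy of the random walk and $\lambda^s<0<\lambda^u$ are the Lyapunov exponents. Its dimension is $\min\{2,1+(\lambda^u+h)/|\lambda^s|\}$. The maps may be far from conservative and may satisfy relations, and no separation or genericity is assumed. The main step, which holds for $C^\infty$ maps, is that the space of unstable foliations is the Poisson boundary of the walk unless the action is affine.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For random compositions of surface diffeomorphisms, the classification of stationary measures comes down, under mild hypotheses, to finite orbits and SRB measures. An SRB measure is smooth along unstable manifolds, but it need not be absolutely continuous on the surface. This paper determines exactly when it is, for analytic Anosov systems on the torus.

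\subsection{Prior results in smooth dynamics and fractal geometry}
Brown and Rodriguez Hertz \cite{BRH17} proved a nonlinear counterpart of the theorem of Benoist and Quint \cite{BQ11}: an ergodic hyperbolic stationary measure on a surface, with random stable direction, is finitely supported or SRB. If the maps preserve area, the SRB measure is absolutely continuous. The dissipative case was left open.

Brown, Lee, Obata and Ruan \cite{BLOR24} obtained absolute continuity, with an $L^2$ density, for small perturbations of two area-preserving Anosov diffeomorphisms with common cones. Their method is that of Tsujii \cite{Ts01,Ts05}. In \cite{BLOR25} they treated perturbations of conservative systems on any surface that are uniformly expanding in the future and the past. In higher dimension, B\'enard and Zhang \cite{BZ26} prove rigidity and equidistribution near the conservative regime, and \cite{BEFR26} gives criteria for the absolute continuity of invariant measures. Far from the conservative regime, Brown and Lee \cite{BL26} express the dimension of a hyperbolic stationary measure through its Furstenberg entropy. That entropy depends on how the images of the measure overlap, and their formula does not evaluate it.

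Fractal geometry suggests that the Furstenberg entropy should be as large as it can be. For self-similar measures on the line, Hochman \cite{Ho14} proved this under exponential separation, and \cite{OAI26} proves it in general, with the random walk entropy in place of the Shannon entropy. Ren and Shen \cite{RS21} and Ren \cite{Re22} obtained dimension formulas for all non-degenerate analytic Weierstrass graphs and solenoidal attractors. These are theorems about dimension, and they do not decide absolute continuity.

\subsection{Overview of new results}
We work in the setting of \cite{BLOR24}, with analytic maps but with no closeness to conservative ones. We show that absolute continuity is governed by a single inequality: the entropy of the walk must exceed the mean rate of area contraction. The criterion is necessary and sufficient, it includes the critical case, and it has no exceptional parameters.

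The proof has two parts. First, if the SRB measure is singular, then a typical point determines its unstable foliation. We deduce this from the converse of Pansu's theorem \cite{DMMPR}, applied to jets of unstable leaves. Second, the unstable foliation determines the random walk up to sublinear entropy. This is the main part. Its difficulty is that the group need not be discrete, and that distinct words may be closer than any prescribed function of their length.

\subsection{Setting and statement of the main theorem}
Let $S$ be a finite set of $C^\infty$ diffeomorphisms of $\TT^2=\RR^2/\ZZ^2$, and let $\mu$ be a probability measure with support $S$. A word $u=f_1\cdots f_n$ in $S$ acts as $f_1\circ\dots\circ f_n$. Our first condition is the following.
\begin{enumerate}
\item[\textbf{(H1)}] There are continuous fields of closed cones $\cC^u,\cC^s$, meeting only at $0$, such that $Df$ maps $\cC^u$ into its interior and $Df^{-1}$ maps $\cC^s$ into its interior for each $f\in S$. There are $c,\chi>0$ such that, for each word $u$ of length $n$, $Du$ expands vectors of $\cC^u$, and $Du^{-1}$ expands vectors of $\cC^s$, by at least $ce^{\chi n}$.
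\end{enumerate}
Then every \emph{past} $\omega=f_1f_2\cdots$ has an unstable line field $E^u_\omega$ and foliation $\cF^u_\omega$. Every \emph{future} $\theta=\cdots g_2g_1$ has a stable line field $E^s_\theta$ and foliation $\cF^s_\theta$. The second condition says that both are random.
\begin{enumerate}
\item[\textbf{(H2)}] For every $x\in\TT^2$, neither $\omega\mapsto E^u_\omega(x)$ nor $\theta\mapsto E^s_\theta(x)$ is constant.
\end{enumerate}
This is weaker than the transversality conditions (C3) and (C4) of \cite{BLOR24}. Under (H1) there is a unique stationary SRB measure $\nu$. Its Lyapunov exponents satisfy $\lambda^s<0<\lambda^u$ and
\[
\lambda^u+\lambda^s=\iint\log\Jac f\,d\nu\,d\mu(f),\qquad \Jac f:=|\det Df|.
\]
The \emph{random walk entropy} is $h=\lim_n\frac1nH(\mu^{*n})$, where $\mu^{*n}$ is regarded as a measure on diffeomorphisms. It equals the Shannon entropy $H(\mu)$ when $S$ generates a free semigroup.

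\begin{ltheorem}\label{thm.A}
Suppose that the maps in $S$ are real-analytic and satisfy \textup{(H1)} and \textup{(H2)}. Then $\nu$ is absolutely continuous if
\[
h+\lambda^u+\lambda^s>0,
\]
and it is singular otherwise. In both cases the Furstenberg entropy of $\nu$ equals $\min\{h,-\lambda^u-\lambda^s\}$, and $\nu$ is exact dimensional with
\[
\dim\nu=\min\Big\{2,\ 1+\frac{\lambda^u+h}{|\lambda^s|}\Big\}.
\]
\end{ltheorem}

\begin{eg}
The matrices $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}3&5\\1&2\end{smallmatrix}\right)$ of \cite{BLOR24} generate a free semigroup. Let $f,g$ be any analytic maps in these homotopy classes satisfying (H1) and (H2), and let $\mu=p\delta_f+(1-p)\delta_g$. Then $\nu$ is absolutely continuous exactly when
\[
-p\log p-(1-p)\log(1-p)>-\int\big(p\log\Jac f+(1-p)\log\Jac g\big)\,d\nu .
\]
This holds at $p=\frac12$ if both Jacobians exceed $\frac12$. It fails for $p$ near $1$ if $f$ contracts area on average for its own SRB measure. So both behaviours can occur for one pair of maps.
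\end{eg}

Combined with \cite{BRH17}, the theorem describes all stationary measures.

\begin{cor}\label{cor.all}
In the setting of Theorem \ref{thm.A}, if $h+\lambda^u+\lambda^s>0$, every ergodic stationary measure is finitely supported or absolutely continuous. Otherwise there is no absolutely continuous stationary measure.
\end{cor}

Absolute continuity is also stable, and the perturbation need not be analytic.

\begin{cor}\label{cor.stable}
In the setting of Theorem \ref{thm.A}, suppose that $\nu$ is absolutely continuous. Then there is $r$ such that the stationary SRB measure remains absolutely continuous when the weights are slightly changed and the maps are replaced by $C^r$-close $C^\infty$ maps.
\end{cor}

We say that $S$ is \emph{affine} if one $C^1$ diffeomorphism conjugates all of its elements to affine maps. In that case the unstable foliation sees only the linear parts. In every other case it sees the whole walk.

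\begin{ltheorem}\label{thm.B}
Suppose that $S$ consists of $C^\infty$ maps, satisfies \textup{(H1)} and \textup{(H2)}, and is not affine. Then the law of $\cF^u_\omega$, for $\omega$ distributed by $\mu^\NN$, has Furstenberg entropy $h$. Consequently the space of unstable foliations is the Poisson boundary of the random walk.
\end{ltheorem}

Analyticity enters the proof of Theorem \ref{thm.A} only once, to show that unstable leaves with contact of infinite order belong to the same foliation. The theorem holds for every $C^\infty$ system with this property. Unlike \cite{BLOR24}, we obtain no $L^2$ bound on the density.

\section{Preliminaries}

We assume (H1) and (H2) throughout. The letters $C,c$ denote positive constants that do not depend on the words or points involved, and $a\asymp b$ means $cb\le a\le Cb$. Fix $\Lambda\ge\max\{2,e^\chi\}$ such that $\|Du^{\pm1}\|\le\Lambda^n$ and $\|D^2u^{\pm1}\|\le\Lambda^{3n}$ for all words $u$ of length $n$. For homeomorphisms $w,z$ of $\TT^2$ put
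\[
D(w,z)=\sup_xd(wx,zx),\qquad D(w)=D(w,\id).
\]

\subsection{Stable and unstable manifolds}
Concatenation is written in the order of composition, so $u\cF^u_\omega=\cF^u_{u\omega}$ and $u^{-1}\cF^s_\theta=\cF^s_{\theta u}$. The first letter of a future is its rightmost one. We use the following standard facts, which hold uniformly in the words; see \cite{KH95,LQ95}, and \cite{KL91} for (F2).
\begin{enumerate}
\item[(F1)] The line fields are H\"older in the point and the word. The leaves are uniformly $C^\infty$, and they are analytic if the maps are. There is a local product structure, and holonomies are $C^1$.
\item[(F2)] There are $C^\infty$ parametrizations $\Phi^s_{\theta,x}\colon E^s_\theta(x)\to\cF^s_\theta(x)$, tangent to the identity at $0$ and continuous in $(\theta,x)$ in the $C^\infty_{\rm loc}$ topology, with $u\circ\Phi^s_{\theta u,x}=\Phi^s_{\theta,ux}\circ Du(x)$. There are similar maps $\Phi^u_{\omega,x}$. We identify their domains with $\RR$ isometrically.
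\item[(F3)] Let $J^s(u,x)$ and $J^u(u,x)$ be the norms of $Du(x)$ on $E^s_{\theta u}(x)$ and $E^u_\omega(x)$. Up to bounded factors, they do not depend on $\theta$ and $\omega$. They and $\Jac u(x)$ change by a bounded factor when $x$ moves a bounded distance along a leaf of $\cF^s_{\theta u}$, or $ux$ moves a bounded distance along a leaf of $\cF^u_{u\omega}$.
\end{enumerate}

\begin{lem}\label{lem.minimal}
For each $\varepsilon>0$ there is $R$ such that every arc of length $R$ in a leaf of any $\cF^s_\theta$ meets every curve of length $\varepsilon$ tangent to $\cC^u$. The same holds with $s$ and $u$ exchanged.
\end{lem}

\begin{proof}
By compactness it suffices to show that each $\cF^s_\theta$ is minimal. It has no closed leaf, since the future would contract such a leaf to an arbitrarily short closed curve tangent to $\cC^s$. By Kneser's theorem it is the suspension of a circle homeomorphism without periodic points. If it is not minimal, some arc tangent to $\cC^u$ meets every leaf at most once. The images of this arc under the future have the same property for the corresponding stable foliations. But they become arbitrarily long, so they return close to themselves and meet some local stable leaf twice.
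\end{proof}

\subsection{Stationary measure and entropy}
The SRB measure is described by a probability $\PP$ on pairs $(\omega,x)$; see \cite[Ch.~VII]{LQ95} and \cite[\S2]{BLOR24}. Here $\omega=f_1f_2\cdots$ has law $\mu^\NN$ and $x$ has law $\nu$. Write $u_n=f_1\cdots f_n$ and $x_n=u_n^{-1}x$, and let $\sigma$ be the shift. The pair $(\sigma^n\omega,x_n)$ has law $\PP$ and is independent of $f_1,\dots,f_n$, and this process is ergodic. The conditional law $\nu_\omega$ of $x$ is an average of probability measures on unit arcs of $\cF^u_\omega$, with densities $\asymp1$. By ergodicity, $\nu$ is either absolutely continuous or singular.

We write $H(\cdot\mid\cdot)$ for conditional entropy and $I(\cdot\,;\cdot)$ for mutual information. Put
\[
\beta=\cF^u_\omega,\qquad\beta_n=\cF^u_{\sigma^n\omega}=u_n^{-1}\beta .
\]
The Furstenberg entropies of $\nu$ and of the law of $\beta$ are
\[
h_\nu=I(f_1;x),\qquad h_\beta=I(f_1;\beta).
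\]
Let $z$ be one of $x$, $\beta$ or $(x,\beta)$. Then $u_n^{-1}z$ is independent of $f_1,\dots,f_n$, so the chain rule gives
\begin{equation}\label{eq.chain}
nI(f_1;z)=I(f_1,\dots,f_n;z)=I(u_n;z)\le H(\mu^{*n}).
\end{equation}
In particular $I(f_1;z)\le h$. We also have
\begin{equation}\label{eq.pos}
h_\beta>0 .
\end{equation}
Indeed, otherwise the law of $\beta$ is invariant under each $f\in S$. Iterating $f$ shows that it is the Dirac mass at the unstable foliation of $f$, contrary to (H2).

\subsection{H\"older regularity of the random directions}
The next lemma and its proof are those of \cite[\S6]{BLOR24}.

\begin{lem}\label{lem.holder}
There is $\alpha>0$ such that for every point $y$, line $l$ and $r>0$,
\[
\mu^\NN\{\omega:\angle(E^u_\omega(y),l)\le r\}\le Cr^\alpha .
\]
The same holds for $E^s_\theta$.
\end{lem}

\begin{proof}
Let $p(r)$ be the supremum of the left side over $y$ and $l$. By (H2) and compactness there are $k$ and $r_0$ with the following property: for all $y,l$, some word $v$ of length $k$ has $\angle(E^u_{v\omega}(y),l)>r_0$ for all $\omega$. Conditioning on the first $k$ letters gives $p(r)\le(1-\min_f\mu(f)^k)\,p(\Lambda^{2k}r)$ for $r\le r_0$. Now iterate.
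\end{proof}

\section{Furstenberg entropy of singular SRB measures}

The results of this section do not use (H2).

\begin{lem}\label{lem.upper}
We have $h_\nu\le-\lambda^u-\lambda^s$, with equality if $\nu$ is absolutely continuous.
\end{lem}

\begin{proof}
Let $\cQ$ be the partition into dyadic squares of side $r$. By \eqref{eq.chain},
\[
nh_\nu=\lim_{r\to0}\EE\big[H_\nu(\cQ)-H_\nu(u_n^{-1}\cQ)\big].
\]
Fix a word $u$ and let $r$ be small. The atom of $u^{-1}\cQ$ containing $y$ meets at most $C/J^s(u,y)$ atoms of $\cQ$. Hence $H_\nu(\cQ\mid u^{-1}\cQ)\le-\int\log J^s\,d\nu+C$. The same atom meets any unit unstable arc in a set of length at most $Cr/J^u(u,y)$, while the arc meets at most $C/r$ atoms of $\cQ$. Conditioning on the arc $\gamma$ in the description of $\nu_\omega$, we get
\[
H_\nu(u^{-1}\cQ\mid\cQ)\ge H(u^{-1}\cQ\mid\gamma)-H(\cQ\mid\gamma)\ge\int\log J^u\,d\nu-C .
\]
Subtracting and averaging over $u$ gives $nh_\nu\le-n(\lambda^u+\lambda^s)+C$, and the inequality follows.

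If $\nu$ has density $\rho$, then
\begin{equation}\label{eq.RN}
\log\frac{\PP(f_1\mid x)}{\mu(f_1)}=\log\rho(x_1)-\log\rho(x)-\log\Jac f_1(x_1).
\end{equation}
The left side is integrable, with mean $h_\nu$. So $\log\rho(x_1)-\log\rho(x)$ is an integrable coboundary, and it has mean zero.
\end{proof}

We will use the following consequence of \cite[Theorems 1.1 and 1.2]{DMMPR}. The Euclidean case is in \cite{DR16}.

\begin{theorem}[De Philippis, Marchese, Merlo, Pinamonti, Rindler]\label{thm.pansu}
Let $m$ be a Radon measure on a Carnot group, singular with respect to Haar measure. There is a measurable field $V(z)$ of proper subspaces of the horizontal layer with the following property. If $(\gamma_\tau)$ is a measurable family of Lipschitz horizontal curves with $\int\mathcal H^1|_{\gamma_\tau}\,d\tau\ll m$, then for almost every $\tau$ the direction of $\gamma_\tau$ at $z$ lies in $V(z)$ for $\mathcal H^1$-almost every $z\in\gamma_\tau$.
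\end{theorem}

Here $V$ is the horizontal part of the decomposability bundle of $m$, which by definition contains these directions. By the second cited theorem, Lipschitz functions are almost everywhere Pansu differentiable on the set where the bundle is the whole group. By the first, $m$ is absolutely continuous on that set, so the set is null.

Let $j^k=j^k(\omega,x)$ be the $k$-jet at $x$ of the leaf $\cF^u_\omega(x)$, including the point $x$.

\begin{prop}\label{prop.jets}
If $\nu$ is singular, then for every $k$ the jet $j^k$ is almost surely a function of $x$.
\end{prop}

\begin{proof}
Work in a small box with coordinates $(t,y)$ in which unstable leaves are graphs over $t$. Then $j^k=(t,y_0,\dots,y_k)\in\RR^{k+2}$. This jet space is a Carnot group. Its Haar measure is Lebesgue measure, and its horizontal layer is spanned by
\[
X_1=\partial_t+y_1\partial_{y_0}+\dots+y_k\partial_{y_{k-1}},\qquad X_2=\partial_{y_k}.
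\]
The lift of a graph is horizontal, with direction $X_1+y_{k+1}X_2$. The law $m$ of $j^k$ over the box is equivalent to an average of length measures on lifted leaves. It is singular, because its projection $\nu$ is. By Theorem \ref{thm.pansu}, $X_1+y_{k+1}X_2$ lies almost surely in a line that depends only on $j^k$. So $j^{k+1}$ is a function of $j^k$, and we conclude by induction from $j^0=x$.
\end{proof}

\begin{cor}\label{cor.foliation}
If the maps are analytic, then $\beta$ is determined by the sequence $(j^k)_{k\geq0}$. If moreover $\nu$ is singular, then $h_\nu\ge h_\beta$.
\end{cor}

\begin{proof}
Two analytic leaves with the same infinite jet at a point coincide. Leaves are dense, so the two continuous line fields coincide. If $\nu$ is singular, $\beta$ is therefore a function of $x$.
\end{proof}

\section{Maps between unstable foliations}

Suppose that two pasts have the same unstable foliation. In this section we show that, once a small amount of information about them agrees, their initial products are superexponentially close.

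\subsection{Preparatory lemmas}
The first lemma is in the spirit of the simultaneous linearization results of Brown and Shi \cite{BS26}.

\begin{lem}\label{lem.nonaffine}
If $S$ is not affine, then some word $g$ has two fixed points whose stable multipliers have different moduli.
\end{lem}

\begin{proof}
Assume that there is no such word. Let $T$ be the skew product on $S^\ZZ\times\TT^2$. Let $\psi$ be the logarithm of the norm of the derivative cocycle on $T\TT^2/E^u$. The fibre powers of $T$ are hyperbolic, and they are transitive by Lemma \ref{lem.minimal}. On the second fibre power, $\psi(\cdot,x)-\psi(\cdot,y)$ has zero sum over every periodic orbit. By Liv\v sic's theorem it is the coboundary of a H\"older function $\Psi(\cdot,x,y)$. The function $\Psi(\cdot,x,y)+\Psi(\cdot,y,z)+\Psi(\cdot,z,x)$ is invariant, hence constant. It follows that $\Psi(\cdot,x,y)=\varphi(\cdot,x)-\varphi(\cdot,y)+\text{const}$ for a H\"older $\varphi$, and that $\psi-\varphi\circ T+\varphi$ does not depend on $x$.

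Multiply the unit conormal of $E^u$ by $e^{-\varphi}$. For each sequence in $S^\ZZ$ this gives a $1$-form $\alpha$ with kernel $E^u$. These forms are uniformly $\vartheta$-H\"older for some $\vartheta>0$, and $|\alpha|\asymp1$. A word $u$ pushes each of them to a constant multiple of another. The constant has modulus $\asymp1/J_u$, where $J_u\asymp J^s(u,x)$ for all $x$.

Measure the derivative of an unstable holonomy with $\alpha$. It is unchanged when we pull back by the past, and it tends to $1$ as we do so. Thus $\alpha$ is holonomy invariant, and so it is closed.

Let $V$ be the span of these forms, and suppose that $d\phi\in V$ for a function $\phi$ on $\TT^2$. Then $\phi\circ u^{-1}$ is $O(1)$ in $C^0$ and $O(1/J_u)$ in $C^{1+\vartheta}$. By interpolation it is $o(1/J_u)$ in $C^1$ as the length of $u$ grows. Taking for $u$ the initial words of a future $\theta$, we find that $d\phi$ vanishes on $E^s_\theta$. By minimality $\phi$ is constant.

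So $V$ embeds in $H^1(\TT^2,\RR)$. By (H2), $V$ maps onto $T^*_x\TT^2$ for each $x$. Both maps are therefore isomorphisms. Integrating the forms of $V$ gives a $C^1$ diffeomorphism onto a flat torus. As $V$ is invariant, this diffeomorphism conjugates $S$ to affine maps.
\end{proof}

For the rest of this section $S$ is not affine, and we fix a word $g$ as in Lemma \ref{lem.nonaffine}. The following use of Herman's theorem is classical; compare \cite{Gh93}.

\begin{lem}\label{lem.rough}
There is $r_g$ such that the unstable line field $E^u_g$ of $g$ is not $C^{r_g}$ along any stable arc of $g$.
\end{lem}

\begin{proof}
At $\Phi^s_x(t)$, $|t|\le1$, write $E^u_g$ as the span of $n+e_x(t)(\Phi^s_x)'(t)$, where $n$ is the unit normal to the stable leaf. The functions $e_x$ are uniformly bounded. Invariance under $g^L$ reads
\[
e_x(t)=A_x(t)\,e_{g^Lx}(\kappa t)+B_x(t).
\]
Here $|\kappa|\le Ce^{-\chi L}$, the functions $A_x,B_x$ are smooth uniformly in $x$, and $|A_x|\le C^L$. For suitable $r=r_g\ge6$ and $L$, interpolation gives $\|e_x\|_{C^r}\le\frac12\|e_{g^Lx}\|_{C^r}+C$.

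Suppose that $E^u_g$ is $C^r$ along one stable arc. We then get a uniform $C^r$ bound along its backward images, which become dense. So $E^u_g$ is uniformly $C^{r-1}$ along all stable leaves. It is also smooth along unstable leaves, so it is $C^4$ by Journ\'e's lemma \cite{Jo88}.

The return map of the unstable foliation to a closed transversal is now a $C^4$ circle diffeomorphism. Its rotation number is a quadratic irrational, because $g$ is topologically conjugate to an automorphism. By Herman's theorem \cite{He79} it is $C^1$ conjugate to a rotation. So the invariant transverse measure, which is unique up to scale, has a continuous positive density. The map $g$ multiplies this measure by a constant. Hence all fixed points have stable multipliers of the same modulus, contrary to the choice of $g$.
\end{proof}

\subsection{Links}

\begin{dfn}
A \emph{link} from $(\theta,\omega)$ to $(\theta',\omega')$ is a $C^\infty$ diffeomorphism $w$ such that $w\cF^u_\omega=\cF^u_{\omega'}$ and $w\circ\Phi^s_{\theta,x}=\Phi^s_{\theta',wx}\circ Dw(x)$ for all $x$.
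\end{dfn}

Links arise as follows. Suppose that $\cF^u_\omega=\cF^u_{\omega'}$, and let $u_i,u_i'$ be the initial words of $\omega,\omega'$. Then for any future $\theta_0$, the map $(u_i')^{-1}u_i$ is a link from $(\theta_0u_i,\sigma^i\omega)$ to $(\theta_0u'_i,\sigma^i\omega')$.

\begin{lem}\label{lem.near}
For each $\varepsilon>0$ there are $m_0$ and $c_0>0$ with the following property. Let $w$ be a link whose futures $\theta,\theta'$ share their first $m_0$ letters. Suppose that $d(wx,x)\le c_0$ and $|Dw(x)\xi-\xi|\le c_0|\xi|$ for some $x$ and some nonzero $\xi\in E^s_\theta(x)$. Then $D(w)\le3\varepsilon$.
\end{lem}

\begin{proof}
Let $R$ be given by Lemma \ref{lem.minimal}, and let $I$ be the stable arc of length $2R$ centred at $x$. By (F2), if $m_0$ is large and $c_0$ is small, then $w$ moves points of $I$ by at most $\varepsilon$, and $wI$ has length at least $R$. Any $y\notin I$ lies in an open arc of $\cF^u_\omega$ that misses $I$ and has its endpoints in $I$. This arc has length at most $\varepsilon$. Its image is an unstable arc that misses $wI$, so the image also has length at most $\varepsilon$. Hence $d(wy,y)\le3\varepsilon$.
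\end{proof}

\subsection{A key estimate for links}
A \emph{sequence of links over} the word $a_{m-1}\cdots a_{-m}$ consists of links $w_j$ from $(\theta_j,\omega_j)$ to $(\theta'_j,\omega'_j)$, for $|j|\le m$, such that
\[
w_{j+1}=a_jw_ja_j^{-1},\qquad\omega_{j+1}=a_j\omega_j,\qquad\theta_j=\theta_{j+1}a_j,
\]
and likewise for $\omega_j',\theta_j'$. The \emph{middle half} of the word consists of the letters $a_j$ with $-m/2\le j\le m/2-1$.

\begin{prop}\label{prop.key}
There is $\varepsilon_0>0$ such that for every $M>0$ there are a word $a_*$ and an integer $m_1$ with the following property. Let $m\ge m_1$, and let $(w_j)$ be a sequence of links over a word of length $2m$ whose middle half contains $a_*$. If $D(w_j)\le\varepsilon_0$ for all $j$, then $D(w_0)\le e^{-Mm}$.
\end{prop}

\begin{proof}
Take $\varepsilon_0$ much smaller than $\Lambda^{-1}$ times the scale of the local product structure. Write $w_j=\id+Y_j$ with $Y_j\colon\TT^2\to\RR^2$, and put $d_j=\sup|Y_j|=D(w_j)$. Then $\Lambda^{-1}\le d_{j+1}/d_j\le\Lambda$.

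Suppose that $d_0>e^{-Mm}$. Then $d_j\ge e^{-M'm}$ for all $j$, where $M'=M+\log\Lambda$. Fix $r>r_g$ with $\Lambda^2e^{-\chi r}\le e^{-5M'}$. Below, constants may depend on $r$, but not on $m$ or $a_*$.

\smallskip
\emph{Step 1: the displacement along stable leaves.} Let $\|Y_j\|_r$ be the supremum over $x$ of the $C^r$ norm of $Y_j\circ\Phi^s_{\theta_j,x}$ on $[-1,1]$. We claim that
\begin{equation}\label{eq.stable}
\|Y_j\|_r\le Cd_j\qquad\text{for }|j|\le m/2 .
\end{equation}
In the parametrizations (F2), $w_j$ is linear on stable leaves. Its slope is bounded because $d_j\le\varepsilon_0$. So $\|Y_j\|_r\le C$ for all $j$.

Let $G$ be a lift of $(a_{j+L-1}\cdots a_j)^{-1}$ to $\RR^2$. Then
\[
Y_j(\Phi^s_{\theta_j,x}(t))=G\big(z(t)+Y_{j+L}(z(t))\big)-G(z(t)),
\]
where $z(t)=\Phi^s_{\theta_{j+L},G^{-1}x}(\kappa t)$ and $|\kappa|\le Ce^{-\chi L}$. Differentiate $r$ times. The term with the $r$-th derivative of $Y_{j+L}$ is at most $|\kappa|^r\Lambda^L\|Y_{j+L}\|_r$. By the bound just noted, the other terms are at most $C_L\|Y_{j+L}\|_{r-1}$. Interpolating, and dividing by $d_j\ge\Lambda^{-L}d_{j+L}$, we get
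\[
\frac{\|Y_j\|_r}{d_j}\le C(\Lambda^2e^{-\chi r})^L\,\frac{\|Y_{j+L}\|_r}{d_{j+L}}+C_L',
\]
with $C$ independent of $L$. Fix $L$ so that the coefficient is at most $e^{-4M'L}$. All the ratios are at most $Ce^{M'm}$, so iterating from times near $m$ proves \eqref{eq.stable}. In particular, for $|j|\le m/2$,
\begin{equation}\label{eq.sarc}
|Y_j|\ge d_j/2\ \text{ on some arc of $\cF^s_{\theta_j}$ of length }c.
\end{equation}

\emph{Step 2: the displacement across unstable leaves.} Let $x^*$ be the intersection of the local leaf of $\cF^s_{\theta_j}$ through $x$ with the local leaf of $\cF^u_{\omega'_j}$ through $w_jx$. Put
\[
\Delta_j^s(x)=d(x,x^*),\quad\Delta^u_j(x)=d(x^*,w_jx),\quad p_j=\sup\Delta^s_j,\quad q_j=\sup\Delta_j^u .
\]
Then $|Y_j|\asymp\Delta^s_j+\Delta^u_j$. The point $x^*$ is equivariant. So for $i<j$ and $v=a_{j-1}\cdots a_i$,
\begin{equation}\label{eq.equiv}
\Delta_j^s(vx)\asymp J^s(v,x)\Delta^s_i(x),\qquad p_j\le Ce^{-\chi(j-i)}p_i,\qquad q_i\le Ce^{-\chi(j-i)}q_j .
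\end{equation}
We claim that if $|j|\le m/2$ and $p_j\ge e^{-2M'm}$, then
\begin{equation}\label{eq.uarc}
\Delta^s_j\ge cp_j\ \text{ on some arc of $\cF^u_{\omega_j}$ of length }c.
\end{equation}
Choose $x$ with $\Delta_j^s(x)\ge p_j/2$, and pull the arc $\Phi^u_{\omega_j,x}([-1,1])$ back to time $-m$. It becomes $t\mapsto\Phi^u(\kappa t)$ with $|\kappa|\le Ce^{-\chi m/2}$. The image of this short arc under $w_{-m}$ lies in a single local leaf of $\cF^u_{\omega'_{-m}}$. Let $\zeta(t)$ be the signed distance from $\Phi^u(t)$ to that leaf. The function $\zeta$ is uniformly smooth near $0$, and $\Delta^s_{-m}(\Phi^u(\kappa t))\asymp|\zeta(\kappa t)|$. By \eqref{eq.equiv}, (F3) and Taylor's formula,
\[
\Delta^s_j(\Phi^u_{\omega_j,x}(t))\asymp|P(t)+O(|\kappa|^r)|,\qquad|t|\le1,
\]
for a polynomial $P$ of degree less than $r$. Here $|\kappa|^r\le Ce^{-5M'm/2}$ is negligible compared with $p_j$. Such a polynomial has modulus at least half of its maximum on an interval of length $c$. This proves \eqref{eq.uarc}.

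\smallskip
\emph{Step 3: the word $a_*$.} Let $a_*=g^{4k}$ with $k$ large. Along its occurrence, we use the index $n\in\{0,\dots,4k\}$ for the time reached after $n$ applications of $g$. There are two cases.

Suppose first that $q_{2k}\le p_{2k}$. By \eqref{eq.equiv}, $q_n\le Ce^{-2\chi k}p_n$ for $n\le k$. So \eqref{eq.uarc} gives an unstable arc $\gamma$ of length $c$ on which $\Delta_0^s\ge cp_0$. Also \eqref{eq.sarc} gives a stable arc $\gamma'$ of length $c$ on which $\Delta^s_k\ge cp_k$.

Let $y_1,y_2$ be fixed points of $g$ whose stable multipliers have moduli $\kappa_1>\kappa_2$. By Lemma \ref{lem.minimal}, the stable leaf of $y_1$ for $g$ meets $\gamma$ within a bounded distance of $y_1$. At that point $J^s(g^k,\cdot)\asymp\kappa_1^k$, so $p_k\ge c\kappa_1^kp_0$. In the same way, the unstable leaf of $y_2$ for $g$ meets $\gamma'$ at a point $y$ with $J^s(g^k,g^{-k}y)\asymp\kappa_2^k$, so $p_k\le C\kappa_2^kp_0$. These bounds are incompatible for large $k$.

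Suppose next that $q_{2k}>p_{2k}$. Then $p_{3k}\le Ce^{-2\chi k}q_{3k}$ and $q_{3k}\le Ce^{-\chi k}$. At this time both pasts begin with $g^{3k}$ and both futures begin with $g^k$. On the stable arc given by \eqref{eq.sarc}, the vector $Y_{3k}$ is a short chord of an unstable leaf, up to a relative error $O(e^{-2\chi k})$. So its angle with $E^u_g$ tends to $0$ as $k\to\infty$. By \eqref{eq.stable}, $Y_{3k}/d_{3k}$ is bounded in $C^r$ on the arc, and its norm there is at least $\frac12$. If this case occurred for arbitrarily large $k$, a limit would be a nowhere vanishing $C^{r-1}$ section of $E^u_g$ along a stable arc of $g$. This contradicts Lemma \ref{lem.rough}.

So for $k$ large enough, depending on $M$, neither case occurs.
\end{proof}

\section{Growth of displacements under random words}

Proposition \ref{prop.key} says that certain maps are very close to the identity, but it does not say that they are equal to it. Here we show that a map other than the identity cannot stay close to the identity under repeated random conjugation. This remains true if it is modified by short words between the conjugations. No lower bound on the initial displacement is needed.

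Let $L$ be large, and put
\[
\tau=\Lambda^{-10L},\qquad Q=e^{\chi L/4}.
\]
Fix a past $\omega_0$ and a future $\theta_0$. For each $w\ne\id$, choose a point $p(w)$ of maximal displacement, and let $l(w)$ be the line spanned by a shortest vector from $p(w)$ to its image. A word $s$ of length $L$ is \emph{$u$-aligned} with $w$ if
\[
\angle\big(l(w),E^u_{s\omega_0}(p(w))\big)\le Q^{-1}.
\]
It is \emph{$s$-aligned} with $w$ if the same holds with $E^s_{\theta_0s}$ in place of $E^u_{s\omega_0}$. No word is aligned with the identity. By Lemma \ref{lem.holder} and (F1), there is $c_1>0$ such that, for fixed $w$ and random $s$, each of these events has probability at most $e^{-c_1L}$.

\begin{lem}\label{lem.aligned}
Suppose that $0<D(w)\le\tau$ and $D(s^{-1}ws,z)\le QD(w)$. Then $s$ is $u$-aligned with $w$ or $s$-aligned with $z$.
\end{lem}

\begin{proof}
Write $w=\id+Y$, $d=D(w)$ and $\bar w=s^{-1}ws$. Then
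\[
\bar wy-y=Ds(y)^{-1}Y(sy)+O(\Lambda^{3L}d^2),
\]
and the error is $O(d)$. Decompose $Y(sy)$ along $E^u_{s\omega_0}\oplus E^s_{\theta_0}$. If $s$ is not $u$-aligned with $w$, then the stable component at $p(w)$ is at least $cQ^{-1}d$. Hence $D(\bar w)\ge cQ^3d$, and so $D(z)\ge cQ^3d$. On the other hand, $\bar wy-y$ is within $Cd$ of the line $E^s_{\theta_0s}(y)$ for every $y$. Take $y=p(z)$. The angle between $l(z)$ and $E^s_{\theta_0s}(y)$ is at most $CQd/D(z)\le CQ^{-2}\le Q^{-1}$.
\end{proof}

Now let $L=Kn$, and let $s_1,s_2,\dots$ be independent random words of length $L$. A \emph{chain} is a sequence
\begin{equation}\label{eq.rec}
w_0=\id,\qquad w_j=(b_j')^{-1}s_j^{-1}w_{j-1}s_jb_j,
\end{equation}
with $w_1\ne\id$, where $b_j,b_j'$ are arbitrary words of length $n$. These words may depend on all the $s_i$.

\begin{prop}\label{prop.chain}
There are $K\in\NN$, $\eta>0$ and integers $N_0(n)$ such that the following holds with probability tending to $1$ as $n\to\infty$. For every chain there is $1\le N\le N_0(n)$ such that $D(w_j)>\tau$ for at least $\eta N$ indices $j\le N$.
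\end{prop}

\begin{proof}
Put $A=(L+n)\log\Lambda$ and $\gamma=\log Q-n\log\Lambda$. For $K$ large we have $\gamma\ge\chi L/8$ and $A\le2L\log\Lambda$. So $\gamma/(A+\gamma)\ge6\eta$ for some $\eta>0$ independent of $K$ and $n$.

Given a chain, let $a_j=\log D(w_j)\in[-\infty,0]$. We say that $j$ is \emph{covered} by $i\ge j$ if
\[
a_i+A(i-j)\le a_{j-1}+\gamma .
\]

\emph{Step 1: covered indices are exceptional.} Solve \eqref{eq.rec} backwards from the value $\id$ at time $i$, and call the solution $z^i_j$. Put $\bar z^i_j=b_j'z_j^ib_j^{-1}$. For fixed words $b,b'$, this map depends only on $s_{j+1},\dots,s_i$. For the metric $D$, right composition is an isometry, and left composition with a letter or its inverse is $\Lambda$-Lipschitz. Therefore
\[
D(s_j^{-1}w_{j-1}s_j,\bar z^i_j)\le\Lambda^ne^{A(i-j)}D(w_i).
\]
If $j$ is covered by $i$, the right side is at most $QD(w_{j-1})$. If also $w_{j-1}\ne\id$, then Lemma \ref{lem.aligned} shows that one of the following holds:
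\begin{enumerate}
\item[(a)] $D(w_{j-1})>\tau$;
\item[(b)] $s_j$ is $u$-aligned with $w_{j-1}$;
\item[(c)] $s_j$ is $s$-aligned with $\bar z^i_j$.
\end{enumerate}

\emph{Step 2: many indices are covered.} We claim that if $N_0$ is large, every chain has an $N\in[2,N_0]$ such that $w_j\neq\id$ for $1\le j<N$, and at least $3\eta N$ indices $j\in[2,N]$ are covered by some $i\le N$.

Suppose first that $a_i+A(i-1)\le a_1$ for some $i\in[2,N_0]$, and let $N$ be the least such $i$. For $2\le j\le N$ we have
\[
a_{j-1}+A(j-2)\ge a_1\ge a_N+A(N-1).
\]
So $w_{j-1}\neq\id$ and $j$ is covered by $N$.

Otherwise take $N=N_0$, and put $e_j=\min_{j\le i\le N}(a_i+A(i-j))$. Then all $a_j$ with $1\le j\le N$ are finite, $e_1=a_1$ and $e_N\le0$. We always have $e_j\ge e_{j-1}-A$. If $j$ is not covered, then $e_j>a_{j-1}+\gamma\ge e_{j-1}+\gamma$. So the number $V$ of covered indices satisfies
\[
\gamma(N-1-V)-AV\le-a_1 .
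\]
For fixed $n$, the map $w_1=(b_1')^{-1}b_1$ takes finitely many values. Hence $V\ge3\eta N$ if $N_0=N_0(n)$ is large enough. This proves the claim.

Let $i(j)$ be the largest index minimizing $a_i+Ai$ over $[j,N]$. The function $j\mapsto i(j)$ is nondecreasing, and every covered $j$ is covered by $i(j)$.

\smallskip
\emph{Step 3: a union bound.} Suppose that the conclusion fails for some chain. Then, with $N$ as in Step 2, either (b) holds for at least $\eta N$ indices, or (c) holds with $i=i(j)$ for at least $\eta N$ indices.

Fix $N$, the words $b_j,b'_j$ for $j\le N$, the function $i(\cdot)$, and a set $J$ of at least $\eta N$ indices. There are at most $(8|S|^{2n})^N$ choices for each $N$. The map $w_{j-1}$ depends only on $s_1,\dots,s_{j-1}$. Revealing the $s_j$ in increasing order, we see that (b) holds on all of $J$ with probability at most $e^{-c_1L\eta N}$. Revealing them in decreasing order gives the same bound for (c). So the probability of failure is at most
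\[
2\sum_{N\ge2}\big(8|S|^{2n}e^{-c_1\eta Kn}\big)^N .
\]
This tends to $0$ if $c_1\eta K>2\log|S|$.
\end{proof}

\section{Identification of the Poisson boundary}

In this section we prove Theorem \ref{thm.B}. Put
\[
\delta=H(f_1\mid\beta)=H(\mu)-h_\beta .
\]
Since $h_\beta\le h$, we must show that $\delta\le H(\mu)-h$. We cut the past into long spacers and shorter blocks, and we reveal a little side information at each cut. The use of such information recalls the pin-down method of \cite{CFFT}. The spacers will cost only their own share of the conditional entropy. Once they are known, the products of the blocks will cost nothing.

\subsection{Standing assumptions and notation}
Take $K$, $\eta$ and $N_0(n)$ from Proposition \ref{prop.chain}, and fix $\varepsilon\in(0,\frac14)$. For large $n$ put
\[
L=Kn,\qquad\ell=L+n,\qquad m=\lfloor\varepsilon n\rfloor,\qquad t_j=j\ell .
\]
Write $\omega=s_1b_1s_2b_2\cdots$, where the \emph{spacers} $s_j$ have length $L$ and the \emph{blocks} $b_j$ have length $n$. We write $[b_j]$ for the diffeomorphism defined by the word $b_j$.

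We measure the distance between two foliations by the largest angle between their line fields. A map $w$ that sends $\cF^u_\omega$ to $\cF^u_{\omega'}$ moves each leaf by at most $D(w)$. Since leaves have bounded curvature and the line fields are H\"older, there is $\vartheta>0$ such that
\begin{equation}\label{eq.close}
\operatorname{dist}(\cF^u_\omega,\cF^u_{\omega'})\le CD(w)^\vartheta .
\end{equation}
Choose $M$, depending on $K$ and $\varepsilon$, so large that $e^{-Mm}\le\tau$ and $\Lambda^{2L}e^{-\vartheta Mm}\to0$ as $n\to\infty$. Let $a_*$ be the corresponding word from Proposition \ref{prop.key}. Call $j\geq1$ \emph{good} if $a_*$ occurs in the middle half of $f_{t_j-m+1}\cdots f_{t_j+m}$. These events are independent, and their probability tends to $1$.

Fix a future $\theta_0$, a point $y_0$ and a unit vector $\xi_0\in E^s_{\theta_0}(y_0)$. Let $(y_i,\xi_i)$ be the image of $(y_0,\xi_0)$ under $Du_i^{-1}$. The \emph{record} $R_j$ consists of:
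\begin{itemize}
\item the letters $f_i$ with $|i-t_j|\le2m$;
\item for $|i-t_j|\le m$, the cell of $(y_i,\xi_i/|\xi_i|)$ in a fine finite partition of the unit tangent bundle, and the cell of $\log|\xi_i|$ in a fine grid on $\RR$.
\end{itemize}
We choose the mesh according to Lemma \ref{lem.near}, applied with $\varepsilon_0/3$. It does not depend on $\varepsilon$ or $M$. The increments of $\log|\xi_i|$ are bounded, so
\begin{equation}\label{eq.record}
H(R_1)\le C_0(m+\log\ell),\qquad H(R_j\mid R_{j-1})\le C_0(m+\log\ell),
\end{equation}
where $C_0$ depends only on $S$.

\begin{lem}\label{lem.tiny}
Let $n$ be large. Suppose that two pasts $\omega,\omega'$ have the same foliation $\beta$ and the same record $R_j$, and that $j$ is good. Then $w=(u'_{t_j})^{-1}u_{t_j}$ maps $\beta_{t_j}$ to $\beta'_{t_j}$, and $D(w)\le e^{-Mm}$.
\end{lem}

\begin{proof}
The maps $(u_i')^{-1}u_i$ with $|i-t_j|\le m$, taken in decreasing order of $i$, form a sequence of links over $f_{t_j-m+1}\cdots f_{t_j+m}$. The $i$-th map sends $(y_i,\xi_i)$ to $(y_i',\xi_i')$, and its two futures share their first $m$ letters. By Lemma \ref{lem.near}, each of these maps is within $\varepsilon_0$ of the identity. Now apply Proposition \ref{prop.key}.
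\end{proof}

\subsection{Entropy of spacers and blocks}
Fix $N$. Let $\cR=(R_j)_{j\le N+N_0}$ and $\mathbf s=(s_j)_{j\le N+N_0}$. The terms $o(\cdot)$ below refer to $n\to\infty$, and they are uniform in $j$ and $N$.

\begin{lem}\label{lem.spacer}
For $j\le N+N_0$ we have $H(s_j\mid\beta,\cR)\le L\delta+o(n)$.
\end{lem}

\begin{proof}
For $j=1$ this follows from \eqref{eq.chain}. Let $j\ge2$ and $t=t_{j-1}$. Let $\omega'$ be a copy of $\omega$ that is conditionally independent of $\omega$ given $(\beta,\cR)$. Put $\hat\beta_i=(f_{t+1}\cdots f_{t+i})^{-1}\beta'_t$. Then
\[
H(s_j\mid\beta,\cR)\le H(s_j\mid\beta'_t)\le\sum_{i=0}^{L-1}H(f_{t+i+1}\mid\hat\beta_i).
\]
If $j-1$ is good, then Lemma \ref{lem.tiny} and \eqref{eq.close} give
\[
\operatorname{dist}(\hat\beta_i,\beta_{t+i})\le C\Lambda^{2L}e^{-\vartheta Mm}=o(1).
\]
Given $\varepsilon'>0$, choose a Lipschitz map $\mathbf q$ from line fields to probability vectors on $S$, with entries bounded below, such that $\EE[-\log\mathbf q(f_1\mid\beta)]\le\delta+\varepsilon'$. Such a map is obtained by approximating the conditional law of $f_1$ given $\beta$. Then
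\[
H(f_{t+i+1}\mid\hat\beta_i)\le\EE[-\log\mathbf q(f_{t+i+1}\mid\hat\beta_i)]\le\delta+\varepsilon'+o(1).
\]
Since $\varepsilon'$ is arbitrary and $L=Kn$, the lemma follows.
\end{proof}

\begin{lem}\label{lem.block}
For $j\le N$ we have $H\big([b_j]\bigm|\beta,\cR,\mathbf s,[b_1],\dots,[b_{j-1}]\big)=o(n)$.
\end{lem}

\begin{proof}
Let $\omega'$ be a copy of $\omega$ that is conditionally independent of $\omega$ given these data. Put
\[
w_i=(u'_{t_{j-1+i}})^{-1}u_{t_{j-1+i}},\qquad0\le i\le N_0 .
\]
Then $w_0=\id$, and the $w_i$ satisfy \eqref{eq.rec} with the spacers $s_j,s_{j+1},\dots$. If $[b_j]\ne[b'_j]$, they form a chain. By Lemma \ref{lem.tiny}, $D(w_i)\le\tau$ whenever $j-1+i$ is good.

So, outside the exceptional event of Proposition \ref{prop.chain}, the inequality $[b_j]\ne[b_j']$ forces the following: for some $N'\geq1$, at least $\eta N'$ of the indices $j,\dots,j+N'-1$ are not good. If $p=o(1)$ is the probability that an index is not good, this has probability at most $\sum_{N'\ge1}(2p^\eta)^{N'}=o(1)$. Thus $\PP([b_j]\neq[b_j'])=o(1)$. By Fano's inequality, the entropy in question is at most
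\[
H([b_j]\mid[b_j'])\le\log2+o(1)\,n\log|S|.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
By \eqref{eq.chain}, $H(f_1,\dots,f_{N\ell}\mid\beta)=N\ell\delta$. We reveal in turn the records, the spacers, the products $[b_j]$ and the words $b_j$. For the last of these we have
\[
H(b_j\mid[b_j])=nH(\mu)-H(\mu^{*n})\le n(H(\mu)-h).
\]
Together with \eqref{eq.record} and Lemmas \ref{lem.spacer} and \ref{lem.block}, this gives
\[
N\ell\delta\le(N+N_0)\big(C_0\varepsilon n+L\delta+o(n)\big)+Nn\big(H(\mu)-h\big).
\]
Divide by $N$ and let $N\to\infty$. Since $\ell-L=n$, we obtain
\[
\delta\le H(\mu)-h+C_0\varepsilon+o(1).
\]
Letting $n\to\infty$ and then $\varepsilon\to0$ gives $h_\beta=h$.

Finally, $\beta$ is an equivariant function of the path of the walk, so it defines a $\mu$-boundary. A $\mu$-boundary with entropy $h$ is the Poisson boundary \cite{KV83,Ka00}.
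\end{proof}

\section{Absolute continuity of stationary SRB measures}

\subsection{The critical case}
For self-similar measures, singularity at the critical value was studied in \cite{NW05}. In our setting it follows from a Hopf argument.

\begin{prop}\label{prop.critical}
If $\nu$ is absolutely continuous, then $h+\lambda^u+\lambda^s>0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem.upper} and \eqref{eq.chain}, $-\lambda^u-\lambda^s=h_\nu\le h$. Suppose that equality holds. Since $h>0$ by \eqref{eq.pos}, we have $\lambda^u+\lambda^s<0$. In particular $S$ is not affine. By Theorem \ref{thm.B} and \eqref{eq.chain},
\[
I(f_1;x)=I(f_1;\beta)=I(f_1;(x,\beta))=h .
\]
Hence $\PP(f_1\mid x)=\PP(f_1\mid x,\beta)=\PP(f_1\mid\beta)$. So the right side of \eqref{eq.RN} depends only on $\omega$. Iterating, we find that for every word $u$ and almost every $\omega$,
\begin{equation}\label{eq.cob}
\log\Jac u+\log\rho\circ u-\log\rho\quad\text{is constant $\nu_\omega$-almost everywhere.}
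\end{equation}

We claim that the essential oscillation of $\log\rho$ with respect to $\nu_\omega$ is at most $C$, for almost every $\omega$. Choose a compact set $Z$ with $\nu(Z)>\frac12$ on which $\log\rho$ is continuous. For a typical pair $(\theta,\omega)$, let $X$ be the set of points whose whole orbit satisfies the identities \eqref{eq.cob} and visits $Z$ with frequency $\nu(Z)$ in both time directions. Then $\nu_\omega(X)=1$.

Suppose that $y,y'\in X$ lie on one stable leaf, or on one unstable leaf, at bounded distance. In the time direction in which their orbits converge, both orbits are in $Z$ at infinitely many common times. Using \eqref{eq.cob} at these times, together with (F3), we get $|\log\rho(y)-\log\rho(y')|\le C$.

For $\nu_\omega$-almost every point, the point itself and Lebesgue almost every point of its unstable leaf lie in $X$. Take two such points. By Lemma \ref{lem.minimal}, the unit unstable arcs around them contain subarcs related by a stable holonomy of bounded length. This holonomy is $C^1$, so it relates two points of $X$. Three applications of the preceding bound prove the claim.

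The measure $\nu_\omega$ has full support, and $u_*\nu_\omega=\nu_{u\omega}$. So \eqref{eq.cob} and the claim show that $\log\Jac u$ has oscillation at most $2C$ on $\TT^2$, for every word $u$. Since $\Jac u$ has integral $1$, we get $\Jac u\asymp1$. Thus $\lambda^u+\lambda^s=0$, a contradiction.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
Suppose that $\nu$ is singular. By \eqref{eq.pos}, Corollary \ref{cor.foliation} and Lemma \ref{lem.upper},
\[
0<h_\beta\le h_\nu\le-\lambda^u-\lambda^s .
\]
So $S$ is not affine, and Theorem \ref{thm.B} gives $h_\beta=h$. Since $h_\nu\le h$, we conclude that $h_\nu=h$ and $h+\lambda^u+\lambda^s\le0$.

If $\nu$ is absolutely continuous, then $h_\nu=-\lambda^u-\lambda^s<h$ by Lemma \ref{lem.upper} and Proposition \ref{prop.critical}. This proves the criterion and the formula for $h_\nu$.

For the dimension we use \cite[Corollary 1.1]{BL26}. It states that an ergodic stationary measure of a finitely supported walk on a surface, with exponents $\lambda^s<0<\lambda^u$, is exact dimensional with dimension
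\[
\frac{h^{\rm fib}}{\lambda^u}+\frac{h^{\rm fib}+h_\nu}{|\lambda^s|},
\]
where $h^{\rm fib}$ is the fibre entropy. For an SRB measure $h^{\rm fib}=\lambda^u$ \cite{LY88}. Substituting the value of $h_\nu$ finishes the proof.
\end{proof}

\subsection*{The proofs of Corollaries \ref{cor.all} and \ref{cor.stable}}

\begin{proof}[Proof of Corollary \ref{cor.all}]
By (H1), every ergodic stationary measure is hyperbolic. By (H2), its stable direction is random. The main theorem of \cite{BRH17} then says that it is finitely supported or SRB, and in the second case it equals $\nu$. So every stationary measure is a combination of $\nu$ and atomic measures, and the corollary follows from Theorem \ref{thm.A}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.stable}]
We have $h_\beta+\lambda^u+\lambda^s>0$. This follows from Theorems \ref{thm.A} and \ref{thm.B} if $S$ is not affine, and from \eqref{eq.pos} if it is. By Corollary \ref{cor.foliation}, $\lim_kI(f_1;j^k)\ge h_\beta$. So for some $k\ge1$,
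\begin{equation}\label{eq.open}
I(f_1;j^k)+\lambda^u+\lambda^s>0 .
\end{equation}
Perturb the weights, and perturb the maps in the $C^{k+2}$ topology. Condition (H1) persists. The measure $\PP$ varies continuously, because the SRB property with uniform densities passes to limits and the SRB measure is unique. The jet $j^k(\omega,x)$ also varies continuously. Mutual information is lower semicontinuous under weak convergence, so \eqref{eq.open} persists. If the perturbed SRB measure were singular, Proposition \ref{prop.jets} and Lemma \ref{lem.upper} would give $I(f_1;j^k)=h_\nu\le-\lambda^u-\lambda^s$. This contradicts \eqref{eq.open}.
\end{proof}

\end{document}
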